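\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Helmholtz and Schr\"odinger equations outside convex obstacles]
{Uniform Sobolev and endpoint Strichartz estimates in the exterior of an arbitrary convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Dirichlet Laplacian outside a convex body in dimension $n\geq3$, with no assumption on the regularity or the curvature of the boundary. We prove the uniform Sobolev inequality of Kenig, Ruiz and Sogge, and all the global Strichartz estimates for the Schr\"odinger equation, including the double endpoint. The main step is a resolvent estimate, uniform in the frequency, whose weight is the inverse of the distance to the obstacle. The constants depend only on the dimension and on the constant in Hardy's inequality.
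\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is concerned with the Helmholtz equation
\begin{equation}\label{eq:helm}
  \Delta u+zu=f\quad\text{in }E,\qquad u|_{\partial E}=0,
\end{equation}
where $z\in\C$, $E=\R^n\setminus\Omega$, $n\geq3$ and $\Omega$ is convex, and with the associated evolution
\begin{equation}\label{eq:schr}
  i\partial_tu+\Delta u=F\quad\text{in }\R\times E,\qquad u|_{\R\times\partial E}=0,\qquad u(0)=u_0.
\end{equation}

In the whole space two kinds of estimates are available at all frequencies. The first kind consists of weighted $L^2$ bounds, such as those of Agmon and H\"ormander \cite{AH}, Kato and Yajima \cite{KY}, and Perthame and Vega \cite{PeV}. Barcel\'o, Fanelli, Ruiz and Vilela \cite{BFRV} used Morawetz multipliers to obtain such bounds outside star-shaped Lipschitz obstacles, with electromagnetic potentials. Cacciafesta, D'Ancona and Luc\`a \cite{CDL} added variable coefficients. The second kind consists of $L^p$ bounds, above all the uniform Sobolev inequality of Kenig, Ruiz and Sogge \cite{KRS} and the Strichartz estimates, whose endpoint is due to Keel and Tao \cite{KT}. These are the bounds needed for critical potentials and nonlinear problems, and they are a main motivation for the first kind.

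Outside an obstacle, the second kind is much less understood. For smooth non-trapping obstacles, Strichartz estimates are known with a loss of derivatives \cite{BGT} or for a restricted set of exponents \cite{PlV}, \cite{BSS}. For smooth obstacles with positive curvature, the Melrose--Taylor parametrix gives the non-endpoint estimates without loss. This was shown by Smith and Sogge \cite{SS} for waves and by Ivanovici \cite{Iv} for \eqref{eq:schr}. For these obstacles the endpoint in dimension three follows from the dispersive estimate of Ivanovici and Lebeau \cite{IL}. In dimension $n\geq4$ the dispersive estimate is false, even outside a ball \cite{IL}, \cite{Iv2}. The preprint \cite{GT} announces endpoint estimates for smooth non-trapping obstacles; we know of no published version and do not use it. For non-smooth obstacles, lossless estimates were proved outside planar polygons by Baskin, Marzuola and Wunsch \cite{BMW}.

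We show that convexity alone is enough, endpoints included. Throughout, $\Omega\neq\R^n$ is a nonempty closed convex set, and
\begin{equation*}
  d(x)=\operatorname{dist}(x,\Omega),\qquad 2^*=\frac{2n}{n-2},\qquad 2_*=\frac{2n}{n+2}.
\end{equation*}
A pair $(p,q)$ is \emph{admissible} if $2\leq p\leq\infty$ and $2/p+n/q=n/2$. We assume Hardy's inequality
\begin{equation}\label{eq:H}
  \|u/d\|_{L^2(E)}\leq C_0\|\nabla u\|_{L^2(E)},\qquad u\in C_c^\infty(E).\tag{H}
\end{equation}
It holds for every compact convex set with nonempty interior (Remark \ref{rem:hardy}).

\begin{theorem}\label{thm:helm}
Let $n\geq3$ and let $\Omega$ be a closed convex set satisfying \eqref{eq:H}. There is $C=C(n,C_0)$ such that, for every $z\in\C$, any solution $u\in H^1_0(E)$ of \eqref{eq:helm} with $f=f_1+f_2$ satisfies
\begin{equation}\label{eq:mainhelm}
  \|u\|_{L^{2^*}(E)}+\|u/d\|_{L^2(E)}\leq C\left(\|d\,f_1\|_{L^2(E)}+\|f_2\|_{L^{2_*}(E)}\right).
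\end{equation}
\end{theorem}

\begin{remark}[The assumption]\label{rem:hardy}
Suppose $B(0,r)\subset\Omega\subset\overline B(0,R)$, and let $\rho(\omega)\omega\in\partial\Omega$ for $|\omega|=1$. The gauge of $\Omega$ is $r^{-1}$-Lipschitz, so $d(s\omega)\geq(r/R)(s-\rho(\omega))$. Apply the one-dimensional Hardy inequality to $s^{(n-1)/2}u(s\omega)$ on $s>\rho(\omega)$. Since $(n-1)(n-3)\geq0$, we get \eqref{eq:H} with $C_0=2R/r$. Unbounded obstacles, such as convex cones with nonempty interior, are also allowed. Conversely, \eqref{eq:mainhelm} with $z\uparrow0$ implies \eqref{eq:H}.
\end{remark}

\begin{remark}[The weight]
Since $d(x)\leq|x-y|$ for $y\in\Omega$, estimate \eqref{eq:mainhelm} contains the Kato--Yajima estimate centred at any point of the obstacle. The weight $1/d$ is critically singular along the whole boundary. For instance, it gives a gain $\lambda^{-2/3}$ in a collar of width $\lambda^{-2/3}$. This is the thinnest of the collars in the refined smoothing estimates considered by Blair \cite{Bl} for strictly convex obstacles.
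\end{remark}

We deduce Theorem \ref{thm:helm} from its time-dependent counterpart.

\begin{theorem}\label{thm:schr}
Under the same assumptions there is $C=C(n,C_0)$ such that, for all admissible pairs $(p,q)$, $(\tilde p,\tilde q)$, the solution of \eqref{eq:schr} with $F=F_1+F_2$ satisfies
\begin{equation}\label{eq:mainschr}
  \|u\|_{L^pL^q}+\|u/d\|_{L^2L^2}\leq C\left(\|u_0\|_{L^2}+\|d\,F_1\|_{L^2L^2}+\|F_2\|_{L^{\tilde p'}L^{\tilde q'}}\right).
\end{equation}
The norms are taken over $\R\times E$, and $p=\tilde p=2$ is allowed.
\end{theorem}

Apart from the announcement \cite{GT}, the endpoint seems to be new even for a ball when $n\geq4$.

\begin{remark}[Potentials]
Let $V=V_1+V_2$ be complex valued, with $\|d^2V_1\|_{L^\infty}+\|V_2\|_{L^{n/2}}\leq(2C)^{-1}$. The term $Vu$ can then be absorbed, so both theorems hold for $\Delta-V$. In particular this operator has no eigenvalues. We do not treat magnetic potentials or Neumann conditions, and our proof gives no explicit value of $C$.
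\end{remark}

\begin{remark}[Method]
In any Galilean frame, the distance to the obstacle is a convex function of $(t,x)$. If the weighted estimate failed, a suitable choice of scale, position and velocity would produce in the limit a solution which radiates into no supporting half-space. Such a solution obeys an elliptic equation, and this is incompatible with \eqref{eq:H}. Proofs of resolvent estimates by contradiction are classical; see Burq \cite{Bu}. The use of several half-space representations is inspired by the Rellich theorem of Bonnet-Ben Dhia, Fliss, Hazard and Tonnoir \cite{BFHT}.

For the $L^p$ bounds we build a parametrix which never touches the boundary. Each wave is sent forward or backward in time, whichever takes it away from $\Omega$. The scheme of an outgoing parametrix with errors in the dual of a smoothing space comes from Tataru \cite{Ta}.
\end{remark}

Section \ref{sec:prelim} collects the tools, and Section \ref{sec:proof} contains the proofs of both theorems.

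\section{Preliminaries}\label{sec:prelim}

We write $P=i\partial_t+\Delta$ and $S(t)=e^{it\Delta}$ on $\R^n$, and extend functions on $E$ by zero. The symbols $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ refer to $L^2(\R^{1+n})$, and $\|\cdot\|_2$, $(\cdot,\cdot)$ to $L^2(\R^n)$. We fix three smooth cutoffs with values in $[0,1]$:
\begin{itemize}
\item $\chi(x)$, supported in $|x|<2$ and equal to $1$ for $|x|\leq1$;
\item $\theta(t)$, supported in $|t|<1$ and equal to $1$ near $0$;
\item $\chi_+(s)$, equal to $0$ for $s\leq1$ and to $1$ for $s\geq2$.
\end{itemize}
Let $u,w\in C(\R;L^2)$, with $w$ supported in $\{d\geq\epsilon\}$ and $Pu,Pw\in L^1_{\rm loc}L^2$ on $\{d>\epsilon/2\}$. Mollifying $u$ in $x$, we obtain
\begin{equation}\label{eq:green}
  \tfrac{d}{dt}(u,w)=-i(Pu,w)+i(u,Pw).
\end{equation}

\subsection{Wave packets}
A \emph{moving distance} is a convex function $\varrho:\R^{1+n}\to[0,\infty)$ which is $1$-Lipschitz in $x$. We always put $D(t)=\varrho(t,0)$. Define
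\begin{align*}
  |f|_m^2&=\sum_{|\alpha|\leq m}\|\jp x^m\partial^\alpha f\|_2^2,
  &\{w\}_m&=\sup_t|S(-t)w(t)|_m,\\
  [\psi]_m^2&=\int\jp t^{2m}|\psi(t)|_m^2\,dt,
  &[\psi]_{m,\varrho}&=[\jp{D}^3\psi]_m.
\end{align*}
Let $\T$ be the space of those $\psi$ for which every $[\psi]_m$ is finite.

For $c=(\delta,s,y,\xi)\in2^\Z\times\Z\times\Z^n\times\Z^n$ we set
\begin{align*}
  (T_c\psi)(\delta^2t,\delta x)&=\delta^{-n/2}e^{i(\xi\cdot x-t|\xi|^2)}\psi(t-s,x-y-2t\xi),\\
  d_c(t,x)&=\delta^{-1}d\big(\delta(x+y+2(t+s)\xi)\big),\qquad u_c=T_c^{-1}u.
\end{align*}
Then $d_c$ is a moving distance, $PT_c=\delta^{-2}T_cP$, and $\langle u,\delta^{-2}T_c\psi\rangle=\langle u_c,\psi\rangle$. By a \emph{change of frame} we mean a composition of rotations, space translations and Galilean transformations. These commute with $P$.

\begin{lemma}\label{lem:orth}
Let $m_0=n+4$. Fix $\delta=1$ and $s$, and let the sums run over $y,\xi$. Then
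\begin{equation*}
  \Big\|(\jp{t-s}+d)^3\sum T_c\psi_c\Big\|^2\lesssim\sum[\psi_c]^2_{m_0,d_c},\qquad
  \sup_t\Big\|\sum T_cw_c(t)\Big\|_2^2\lesssim\sum\{w_c\}_{m_0}^2.
\end{equation*}
\end{lemma}

\begin{proof}
The inner product of $e^{i\xi\cdot x}f(x-z)$ and $e^{i\xi'\cdot x}f'(x-z')$ is at most $C\jp{\xi-\xi'}^{-n-1}\jp{z-z'}^{-n-1}|f|_{n+1}|f'|_{n+1}$. By Schur's test, for arbitrary $z_\xi\in\R^n$,
\begin{equation}\label{eq:bessel}
  \Big\|\sum_{y,\xi}e^{i\xi\cdot x}f_{y,\xi}(x-y-z_\xi)\Big\|_2^2\lesssim\sum_{y,\xi}|f_{y,\xi}|_{n+1}^2.
\end{equation}
The second estimate follows after applying $S(s-t)$. For the first, replace $1+d$ by a mollification, whose derivatives of positive order are bounded. Include the weight in each term, and use \eqref{eq:bessel} at each time, together with $d_c(t,x)\leq d_c(t,0)+|x|$.
\end{proof}

Next we sum over times and scales. Let $0<\sigma\leq1$. A pair $(W,e)$ is a \emph{block} of index $(1,s)$ and size $a$ if
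\begin{enumerate}
\item $\|(\jp{t-s}+d)^3e\|\leq a$;
\item $W\in C(\R;L^2)$ vanishes for $t\ll0$, $\sup_t\|W(t)\|_2\leq a$, and $\supp W\subset\{d\geq\sigma\jp{t-s}\}$;
\item $PW-e\in L^1L^2$ is supported in $\{d+|t-s|\leq1/\sigma\}$.
\end{enumerate}
It is a block of index $(\delta,s)$ if these conditions hold for $\delta^{n/2}W(\delta^2t,\delta x)$ and $\delta^{n/2+2}e(\delta^2t,\delta x)$, with the distance $\delta^{-1}d(\delta x)$.

\begin{lemma}\label{lem:sum}
For finitely many blocks with distinct indices,
\begin{equation*}
  \Big\|d\sum e_{\delta,s}\Big\|^2\lesssim\sum a_{\delta,s}^2,\qquad
  \Big\|d^{-1}\sum W_{\delta,s}\Big\|^2\leq C_\sigma\sum a_{\delta,s}^2.
\end{equation*}
The first estimate uses only condition \textup{(1)}.
\end{lemma}

\begin{proof}
Take first $\delta=1$. Since $|\sum e_s|^2\lesssim\sum\jp{t-s}^2|e_s|^2$, we have $\|(1+d)^2\sum e_s\|^2\lesssim\sum a_s^2$.

On the support of $W_{s'}$ we have $\jp{t-s}+d\geq c_\sigma\jp{s-s'}$. If $|s-s'|$ is large, $PW_s=e_s$ there. Integrating \eqref{eq:green} from $-\infty$, we get
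\begin{equation*}
  |(W_s(t),W_{s'}(t))|\leq C_\sigma\jp{s-s'}^{-2}a_sa_{s'}.
\end{equation*}
For bounded $|s-s'|$ this is trivial. At time $t$, only indices with $|s-t|\leq2R/\sigma$ contribute in the region $R\leq d<2R$. Hence
\begin{equation*}
  \iint_{R\leq d<2R}\Big|\sum W_s\Big|^2\leq C_\sigma\int\sum_{|s-t|\leq2R/\sigma}a_s^2\,dt\leq C_\sigma R\sum a_s^2.
\end{equation*}
As $d\geq\sigma$ on the supports, $\|d^{-3/4}\sum W_s\|^2\leq C_\sigma\sum a_s^2$.

By scaling, for general $\delta$ we can write
\begin{equation*}
  d\sum_se_{\delta,s}=\frac{\delta d}{(\delta+d)^2}\,g_\delta,\qquad
  d^{-1}\sum_sW_{\delta,s}=1_{d\geq\sigma\delta}\,(\delta/d)^{1/4}h_\delta,
\end{equation*}
with $\|g_\delta\|^2\lesssim\sum_sa_{\delta,s}^2$ and $\|h_\delta\|^2\leq C_\sigma\sum_sa_{\delta,s}^2$. Both factors are square summable over dyadic $\delta$, uniformly in $x$. The Cauchy--Schwarz inequality completes the proof.
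\end{proof}

\subsection{Removal of distant sources}
For a wave passing an edge at high speed, $D(t)$ may become arbitrarily large within an arbitrarily short time. Thus $[\psi]_{m,\varrho}$ is not controlled by the norms of $\T$. The next lemma repairs this, by solving away the part of $\psi$ which is far from the obstacle.

\begin{lemma}\label{lem:far}
Let $\varrho$ be a moving distance with $D(t_0)\leq A$, where $t_0\in[0,2]$ and $A\geq1$. There are linear maps $\bw:\T\to C(\R;L^2)$ and $\be:\T\to\T$ such that
\begin{equation*}
  P\bw\psi=\psi-\be\psi,\qquad\supp\bw\psi\subset\{\varrho\geq\jp t\},
\end{equation*}
and, with $C_m$ depending only on $m$ and $n$,
\begin{equation}\label{eq:far}
  \{\bw\psi\}_m\leq C_m[\psi]_{2m+8},\qquad[\be\psi]_{m,\varrho}\leq C_mA^4[\jp D^{-1}\psi]_{2m+8}.
\end{equation}
Moreover:
\begin{enumerate}
\item[(a)] $\bw\psi(t)$ depends only on the values of $\psi$ at times between $t_0$ and $t$;
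\item[(b)] $\bw\psi=0$ if $\psi$ is supported at times where $D\leq2A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $r(s)=D(s)/\jp s$ and $\Sigma=\{s:r(s)\geq L_0A\}$, where $L_0\geq12$ is a large dimensional constant. Let $s\in\Sigma$ lie between $t_0$ and $t$, and write $r=r(s)$. Then $\jp s+|t-s|\lesssim\jp t$. By convexity, and since $|s-t_0|\leq3\jp s$,
\begin{equation*}
  D(t)\geq D(s)+|t-s|\frac{D(s)}{2|s-t_0|}\geq\frac{r\jp t}6.
\end{equation*}
So $\varrho\geq\jp t$ on the support of $X_{r,t}(x)=\chi(24x/(r\jp t))$. Let $Z_r=\chi(-i\nabla/\sqrt r)\chi(x/\sqrt r)$ and
\begin{equation*}
  \bw_0\psi(t)=-i\int_{t_0}^t1_\Sigma(s)X_{r(s),t}S(t-s)Z_{r(s)}\psi(s)\,ds.
\end{equation*}
Then $P\bw_0\psi=\psi-\be_0\psi-\mathbf r\psi$, where
\begin{align*}
  \be_0\psi(t)&=\big(1-1_\Sigma(t)X_{r(t),t}Z_{r(t)}\big)\psi(t),\\
  \mathbf r\psi(t)&=i\int_{t_0}^t1_\Sigma(s)\,[P,X_{r(s),t}]\,S(t-s)Z_{r(s)}\psi(s)\,ds.
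\end{align*}

The operator $Z_r$ selects positions and velocities of size $O(\sqrt r)$. If $L_0$ is large, non-stationary phase therefore gives, for all $\alpha$ and $M$,
\begin{equation}\label{eq:nonstat}
  |\partial_x^\alpha S(t-s)Z_rf(x)|\lesssim(r\jp t+|x|)^{-M}\|f\|_2\qquad\text{for }|x|\geq r\jp t/24.
\end{equation}
Since $r\jp t\gtrsim\jp{D(s)}$ and $r\geq L_0$, it follows that
\begin{equation}\label{eq:R}
  [\mathbf r\psi]_m\leq C_mL_0^{-1}\|\jp D^{-1}\psi\|\qquad\text{for all }m.
\end{equation}
By \eqref{eq:nonstat}, dropping $X_{r,t}$ from $\bw_0\psi$ changes it by a function which decays rapidly with all its $x$-derivatives. As $|S(-s)f|_m\lesssim\jp s^m|f|_{2m}$, the map $\bw_0$ satisfies the first bound in \eqref{eq:far}. Off $\Sigma$ we have $D\leq L_0A\jp t$, while on $\Sigma$ we have $|(1-X_{r,t}Z_r)f|_m\lesssim r^{-4}|f|_{m+8}$. In both cases
\begin{equation*}
  \jp{D(t)}^4|\be_0\psi(t)|_m\lesssim A^4\jp t^4|\psi(t)|_{m+8},
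\end{equation*}
so $\be_0$ satisfies the second bound.

Fix $L_0$ so that the constant in \eqref{eq:R} is at most $1/2$ for $m=0$. Then $\psi'=(1-\mathbf r)^{-1}\psi$ exists in $L^2$, and \eqref{eq:R} gives $[\psi'-\psi]_m\lesssim\|\jp D^{-1}\psi\|$ for every $m$. We take $\bw\psi=\bw_0\psi'$ and $\be\psi=\be_0\psi'$. Property (a) holds because $\bw_0$ and $\mathbf r$ are Volterra operators based at $t_0$. Property (b) holds because both annihilate functions which vanish on $\Sigma$.
\end{proof}

\subsection{Solutions which do not radiate}
Let $\ell(t,x)$ be affine, with $\nabla_x\ell\neq0$. After a change of frame, $\ell$ is a positive multiple of $x_1$. Write $x=(x_1,\tilde x)$, and let $(\tau,\eta)$ be dual to $(t,\tilde x)$. The equation $P\Lambda=0$ becomes $\partial_1^2\widehat\Lambda=\mu\widehat\Lambda$, with $\mu=\tau+|\eta|^2$.

\begin{definition}
A distribution $\Lambda\in\mathcal S'(\R^{1+n})$ is \emph{evanescent} in $\{\ell>0\}$ if $P\Lambda=0$ there and, for $x_1>0$, its Fourier transform in $(t,\tilde x)$ is supported in $\{\mu\geq0\}$.
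\end{definition}

\begin{lemma}\label{lem:rigid}
Let $I$ be an open interval, let $\varrho\geq0$ be convex on $I\times\R^n$, and let $O=\{\varrho>0\}$. Assume that $|\nabla_x\varrho|=1$ at the points of $O$ where $\varrho$ is differentiable. Let $\mathcal L$ be the convex hull of the affine functions tangent to $\varrho$ at these points. Suppose that $\Lambda\in\mathcal S'$ is supported in $\overline I\times\R^n$, is not identically zero in $O$, and is evanescent in $\{\ell>0\}$ for all $\ell\in\mathcal L$ with $\nabla_x\ell\neq0$.

Then $I=\R$. Moreover, in a suitable frame $x=(x',x'')$, the function $\varrho$ depends only on $x'$, and in $O$ the Fourier transform of $\Lambda$ in $(t,x'')$ is supported in $\{\tau+|\eta|^2\geq0\}$. The variable $x''$ may be absent.
\end{lemma}

\begin{proof}
The half-spaces $\{\ell>0\}$ with $\ell$ tangent cover $O$, because points of differentiability are dense and $\nabla\varrho$ is locally bounded.

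\emph{Step 1: $I=\R$.} In such a half-space, test $\Lambda$ against $\alpha(x_1)\beta(\tilde x)$, with $\alpha\in C_c^\infty(0,\infty)$ and $\widehat\beta\in C_c^\infty$. We get a tempered distribution in $t$ whose spectrum is bounded below. It is thus a boundary value of a holomorphic function in a half-plane. If $I\neq\R$, it vanishes on a half-line, hence identically. This would give $\Lambda=0$ in $O$.

\emph{Step 2: holomorphic extension.} Call a smooth function $U$ \emph{tame} if $|\partial^\alpha U|\leq C_\alpha\jp{(t,x)}^N$, with $N$ independent of $\alpha$. If $U$ is tame and evanescent in $\{x_1>0\}$, the formula
\begin{equation*}
  U(t,a+ib,\tilde x)=\Big(\cos(b\sqrt\mu)\,U+i\frac{\sin(b\sqrt\mu)}{\sqrt\mu}\,\partial_1U\Big)(t,a,\tilde x)
\end{equation*}
extends it holomorphically to $a>0$, with polynomial growth in all variables. Indeed, by the spectral condition we may multiply both symbols by $\chi_+(3+\jp b^2\mu)$. Each of their derivatives is then polynomially bounded in $(b,\tau,\eta)$, and tameness gives the growth bound. The Cauchy--Riemann equation follows from $\partial_1^2U=\mu U$.

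Fix $q\in O$ and a tangent function $\ell_0$ with $\ell_0(q)>0$. Let $Z\subset\R^{1+n}$ be the span of the gradients of all tangent functions. Then $\varrho$ is invariant under $Z^\perp$. Take small convex perturbations of $\ell_0$ and their positive multiples. Their gradients contain a relatively open cone $\Gamma\subset Z$. The corresponding half-spaces contain a fixed ball $B(q,2\epsilon)$, and $\Lambda$ is evanescent in each of them. We write the elements of $\Gamma$ as positive multiples of $(-2\nu,e)$, with $|e|=1$ and $\nu$ bounded.

Let $U=\Lambda*\phi$, with $\phi\in C_c^\infty(B(0,\epsilon))$ arbitrary. This function is tame. Undoing the Galilean transformation, we see that for $v\in Z^\perp$ the function
\begin{equation}\label{eq:ext}
  s\longmapsto e^{-i\nu s}\,U(q+v+(0,se))
\end{equation}
extends holomorphically to $\Re s>-\epsilon$. It is bounded by a polynomial in $(s,v)$, uniformly over $\Gamma$. The same holds for the derivatives of $U$. If such a function decays exponentially along the positive imaginary axis, it vanishes identically. Indeed, after division by a power of $s+1$ it is bounded in $\Re s\geq0$, and its logarithmic integral on the boundary diverges.

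\emph{Step 3: the obstacle is at rest.} Suppose $(1,0)\in Z$. Then $\Gamma$ contains two elements with the same $e$ and with $\nu<\nu'$. The corresponding functions \eqref{eq:ext} differ by the factor $e^{i(\nu'-\nu)s}$, so the first decays exponentially along the positive imaginary axis. Hence $U(q)=0$ for all $q$ and $\phi$, which is excluded. Therefore $Z^\perp$ contains a vector with nonzero time component. After a change of frame, $Z$ is the space of the variable $x'$ and $Z^\perp$ is that of $(t,x'')$.

\emph{Step 4: the spectrum.} Now let $(\tau,\eta)$ be dual to $v=(t,x'')$, and again put $\mu=\tau+|\eta|^2$. Replace $U$ by its image under a Fourier multiplier in $v$ with symbol in $C_c^\infty(\{\mu<0\})$. Step 2 still applies, with $\nu=0$. We have to show that $U(q)=0$.

For $y\in\Gamma$, let $U^\sharp(y,v)$ be the value at $s=i$ of the extension of $U(q+v+sy)$. It is continuous in $y$ by Vitali's theorem, and so is the corresponding function for each derivative of $U$. For $y'$ near $y$, the identity
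\begin{equation*}
  U(q+v+sy')-U(q+v+sy)=s\int_0^1(y'-y)\cdot\nabla_{x'}U\big(q+v+s(y+\lambda(y'-y))\big)\,d\lambda
\end{equation*}
extends to complex $s$. It gives $\nabla_yU^\sharp=i(\nabla_{x'}U)^\sharp$. Iterating and using $PU=0$, we find that the Fourier transform of $U^\sharp$ in $v$ satisfies
\begin{equation*}
  \Delta_y\widehat{U^\sharp}=|\mu|\,\widehat{U^\sharp}.
\end{equation*}
This transform is supported in a fixed compact subset of $\{\mu<0\}$. By the mean value formula, its average over the boundary of a ball $B(y,r)\Subset\Gamma$ equals $b_r\widehat{U^\sharp}(y)$, where $b_r$ is the average of $\exp(r|\mu|^{1/2}\omega_1)$ over $|\omega|=1$. Near that compact set, $1/b_r$ and each of its derivatives decay exponentially as $r\to\infty$. We may take $y=\lambda e$ and $r$ a small fixed multiple of $\lambda$. Since $U^\sharp$ has polynomial growth, $U^\sharp(\lambda e,0)$ decays exponentially as $\lambda\to\infty$. By Step 2, $U(q)=0$.
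\end{proof}

\section{Proof of Theorems \ref{thm:helm}, \ref{thm:schr}}\label{sec:proof}

\subsection{The weighted estimate}
In the next statement the Dirichlet condition enters only through the requirement $u/d\in L^2$.

\begin{proposition}\label{prop:weight}
Assume \eqref{eq:H}. Let $u\in C(\R;L^2(E))$ have compact support in time, with $u/d\in L^2$ and $Pu=F_1+F_2$ in $\R\times E$. Then
\begin{equation*}
  \|u/d\|\leq C(n,C_0)\left(\|d\,F_1\|+\|F_2\|_{L^1L^2}\right).
\end{equation*}
\end{proposition}

Suppose that this is false. Then there is a sequence of obstacles, with the same constant $C_0$, and of functions $u$ such that
\begin{equation*}
  \|u/d\|=1,\qquad\epsilon_k:=\|d\,F_1\|+\|F_2\|_{L^1L^2}\to0.
\end{equation*}
For the moment we omit the index $k$ from $u$ and $d$.

\subsubsection{Choice of a frame}
Let $J\geq4$ be an integer, to be fixed at the end in terms of $n$ and $C_0$. Put $\mathcal J=(4,2^{3J+2})$ and $A=2^{3J+2}+\sqrt n$. Choose $\zeta\in C_c^\infty(\mathcal J)$ with
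\begin{equation*}
  0\leq\zeta\leq1,\qquad\zeta=1\text{ on }[2^{J+2},2^{2J+2}],\qquad|\zeta'(r)|\leq\frac2{Jr}.
\end{equation*}
Let $g\neq0$ be real, even, smooth and supported in the unit ball of $\R^n$. In this subsection $*$ denotes convolution in $x$. With $Q=[0,1)^{1+n}$, set
\begin{equation*}
  a(c)=\int_Q\zeta(d_c)^2\frac{|u_c*g|^2}{d_c^2},\qquad
  \tilde a(c)=\int_Q1_{\mathcal J}(d_c)\frac{|u_c*g|^2}{d_c^2}.
\end{equation*}
We sum first over $(s,y)$, then over $\xi$ by Parseval's identity for Fourier series, and finally over $\delta$. Each point of $E$ is counted at a number of scales comparable to $J$. Thus, with dimensional constants,
\begin{equation}\label{eq:suma}
  \sum_ca(c)\simeq\sum_c\tilde a(c)\simeq J.
\end{equation}

We need two more local quantities:
\begin{equation*}
  N(c)=\sup\big\{|\langle u_c,\psi\rangle|:[\psi]_{m_0,d_c}\leq1\big\},\qquad
  \Phi_\sigma(c)=\sup_w|\langle u_c,Pw\rangle|.
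\end{equation*}
The last supremum runs over all $w\in C(\R;L^2)$ which are supported in $\{d_c\geq\sigma\jp t\}$, satisfy $\{w\}_{m_0}+[Pw]_{m_0,d_c}\leq1$, and are \emph{one-sided}. This means that $w$ vanishes for $t\ll0$ or for $t\gg0$. We claim that
\begin{equation}\label{eq:sumN}
  \sum_cN(c)^2\lesssim1,\qquad\sum_c\Phi_\sigma(c)^2\leq C_\sigma\epsilon_k^2.
\end{equation}
The first bound is dual to the first estimates of Lemmas \ref{lem:orth} and \ref{lem:sum}. For the second, by time reversal it suffices to consider functions $w_c$ vanishing for $t\ll0$. Let $W=\sum\lambda_cT_cw_c$ be a finite sum with $\sum|\lambda_c|^2=1$. The same lemmas give $\|W/d\|+\|d\,PW\|\leq C_\sigma$. By \eqref{eq:green}, $\sup_t\|W(t)\|_2\leq C_\sigma$ as well, and
\begin{equation*}
  \Big|\sum\overline{\lambda_c}\langle u_c,Pw_c\rangle\Big|=|\langle u,PW\rangle|=|\langle F_1+F_2,W\rangle|\leq C_\sigma\epsilon_k.
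\end{equation*}
This proves \eqref{eq:sumN}.

For fixed $(\delta,\xi)$, regard $a$ and $\tilde a$ as measures on the lattice of points $(s,y)$. Consider the set of those $c$ for which $\tilde a(B)>La(B)$ for some cube $B$ centred at $c$. By the Besicovitch covering theorem, its $a$-measure is at most $C_nL^{-1}\sum\tilde a$. By \eqref{eq:suma}, this is less than $\frac14\sum a$ for some $L=L(n)$.

Next choose $\sigma_k\to0$ so slowly that $\sum\Phi_{\sigma_k}(c)^2\to0$. By \eqref{eq:sumN} and Chebyshev's inequality, there is $c_k$ outside the above set such that
\begin{equation*}
  a(c_k)>0,\qquad N(c_k)^2\lesssim a(c_k),\qquad\Phi_{\sigma_k}(c_k)^2=o(a(c_k)).
\end{equation*}
Put $v_k=a(c_k)^{-1/2}u_{c_k}$, $U_k=v_k*g$, $\varrho_k=d_{c_k}$ and $B_R=[-R,R+1)^{1+n}$. Then, for all integers $R\geq0$,
\begin{equation}\label{eq:norm}
  \int_Q\zeta(\varrho_k)^2\frac{|U_k|^2}{\varrho_k^2}=1,\qquad
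  \int_{B_R}1_{\mathcal J}(\varrho_k)\frac{|U_k|^2}{\varrho_k^2}\leq L\int_{B_R}\zeta(\varrho_k)^2\frac{|U_k|^2}{\varrho_k^2}.
\end{equation}

\subsubsection{Passage to the limit}
From now on we pass to subsequences freely. Since $a(c_k)>0$, there is $t_{0,k}\in[0,1]$ with $D_k(t_{0,k})\leq A$. Let $\bw_k,\be_k$ be given by Lemma \ref{lem:far}, and define
\begin{equation*}
  \Lambda_k(\psi)=\langle v_k,\be_k\psi\rangle,\qquad\psi\in\T.
\end{equation*}
With $m_1=2m_0+8$, the bound on $N(c_k)$ and \eqref{eq:far} give
\begin{equation}\label{eq:temp}
  |\Lambda_k(\psi)|\leq C_J[\jp{D_k}^{-1}\psi]_{m_1}.
\end{equation}
So we may assume that $\Lambda_k\to\Lambda$ pointwise on $\T$. We view $\Lambda$ as a tempered distribution.

Call a sequence $w_k\in C(\R;L^2)$ \emph{escaping} if $\{w_k\}_m+[Pw_k]_m$ is bounded for each $m$, and $\supp w_k\subset\{\varrho_k\geq\sigma\jp t\}$ for a fixed $\sigma>0$. We will prove that
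\begin{equation}\label{eq:norad}
  \Lambda_k(Pw_k)\to0\qquad\text{for every escaping sequence.}
\end{equation}
Let $I_k$ be the interval $\{D_k\leq2A\}$, which contains $t_{0,k}$. Suppose first that $w_k$ vanishes on a half-line with endpoint in $I_k$. By properties (a) and (b) of Lemma \ref{lem:far}, $w_k'=w_k-\bw_kPw_k$ is one-sided. Also $Pw_k'=\be_kPw_k$. By \eqref{eq:far}, $w_k'$ is a bounded multiple of a competitor for $\Phi_{\sigma_k}(c_k)$. Hence $\Lambda_k(Pw_k)=\langle v_k,Pw_k'\rangle\to0$ in this case.

For the general case we need a lower bound on $|I_k|$. We use the following construction. Let $b_k$ be bounded in $L^2(\R^{1+n})$, and supported in a fixed compact set and in $\{\varrho_k\geq2\}$. Split $b_k=b_k^++b_k^-$, according as $\partial_t\varrho_k\geq0$ or $\partial_t\varrho_k<0$, and put
\begin{equation*}
  w_k^\pm(t)=\mp i\int_{\pm(t-s)>0}\theta(t-s)\,b_k^\pm(s)*g\,ds.
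\end{equation*}
By convexity in $t$, these functions are supported in $\{\varrho_k\geq1\}$. They form escaping sequences, and
\begin{equation}\label{eq:bump}
  P(w_k^++w_k^-)=b_k*g+\varphi_k.
\end{equation}
Here $\varphi_k$ is obtained from $b_k^\pm$ by space-time convolution with fixed compactly supported kernels, which are bounded with all their $x$-derivatives. So $\varphi_k\in\T$ depends compactly on $b_k^\pm\in L^2$, and $[\varphi_k]_m\leq C_m\|b_k\|_{L^1}$.

Take $b_k=1_Q\zeta(\varrho_k)^2U_k/\varrho_k^2$. It is bounded in $L^2$ and supported at times in $I_k$. Thus $\be_k(b_k*g)=b_k*g$, and the case of \eqref{eq:norad} already proved applies to $w_k^\pm$. By \eqref{eq:norm} and \eqref{eq:bump},
\begin{equation}\label{eq:nonzero}
  1=\langle v_k,b_k*g\rangle=-\Lambda_k(\varphi_k)+o(1).
\end{equation}
Since $\|b_k\|_{L^1}\lesssim|I_k\cap[0,1]|^{1/2}$, we may assume that all the $I_k$ contain a fixed interval of positive length. Let $\vartheta(t)$ be smooth and pass from $0$ to $1$ inside this interval. Writing $w_k=\vartheta w_k+(1-\vartheta)w_k$, we obtain \eqref{eq:norad} in general.

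\subsubsection{The limit does not radiate}
We may assume that $D_k(t)$ converges in $[0,\infty]$ for every rational $t$. By convexity, along a subsequence, there is a nonempty open interval $I$ such that $\varrho_k\to\varrho$ locally uniformly on $I\times\R^n$, and $D_k\to\infty$ off $\overline I$. We check the hypotheses of Lemma \ref{lem:rigid}.

By \eqref{eq:temp} and dominated convergence, $\Lambda(\psi)=\Lambda(1_I\psi)$. In \eqref{eq:nonzero} we may assume that $\varphi_k\to\varphi$ in $\T$. Then $\Lambda(1_I\varphi)=-1$, and on $I\times\R^n$ the function $\varphi$ is supported in $\{\varrho\geq1\}$. So $\Lambda$ does not vanish identically in $O=\{\varrho>0\}$.

At a point of $O$ where $\varrho$ is differentiable we have $\nabla\varrho_k\to\nabla\varrho$, hence $|\nabla_x\varrho|=1$. It also follows that each $\ell\in\mathcal L$ is a limit of affine functions $\ell_k$ with $\ell_k\leq\varrho_k$ on all of $\R^{1+n}$. Let $\nabla_x\ell\neq0$, and use a frame in which $\ell$ is a positive multiple of $x_1$. Suppose that $w$ is smooth and supported in $\{x_1\geq\sigma\jp t\}$, that $Pw\in\mathcal S$, and that all $\{w\}_m$ are finite. We can place $w$ in a convergent sequence of frames adapted to $\ell_k$. This gives an escaping sequence with $Pw_k\to Pw$ in $\mathcal S$, so \eqref{eq:norad} yields $\Lambda(Pw)=0$. In particular $P\Lambda=0$ in $\{x_1>0\}$.

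For $\beta\in C_c^\infty(\{\mu<0\})$, consider the free solutions
\begin{equation*}
  v_\pm=\int e^{i(\tau t+\eta\cdot\tilde x\pm|\mu|^{1/2}x_1)}\beta(\tau,\eta)\,d\tau\,d\eta.
\end{equation*}
Their initial data have Fourier transforms in $C_c^\infty(\{\pm\xi_1>0\})$. For small $\kappa>0$, non-stationary phase shows that $w=\chi_+(x_1/\jp{\kappa t})v_\pm$ differs from $\chi_+(\pm t)v_\pm$ by a Schwartz function. Hence $\Lambda(Pw)=0$. Also $w-\chi_+(x_1)v_\pm$ is a Schwartz function supported in $x_1\geq1$, where $P\Lambda=0$. Therefore
\begin{equation}\label{eq:wronsk}
  \Lambda\big(P(\chi_+(x_1)v_\pm)\big)=0.
\end{equation}
For $x_1>0$ and $\mu<0$ we have $\widehat\Lambda=\alpha_+e^{i|\mu|^{1/2}x_1}+\alpha_-e^{-i|\mu|^{1/2}x_1}$, with distributions $\alpha_\pm(\tau,\eta)$. Integrating in $x_1$, we see that the left side of \eqref{eq:wronsk} is a nonzero multiple of the pairing of $\alpha_\pm$ with $|\mu|^{1/2}\beta$. So $\alpha_\pm=0$, and $\Lambda$ is evanescent in $\{\ell>0\}$.

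Lemma \ref{lem:rigid} now applies. In particular $I=\R$.

\subsubsection{The contradiction}
We first show that $U_k\to U:=\Lambda*g$ strongly in $L^2_{\rm loc}(\{\varrho>3\})$. Let $b_k\rightharpoonup b$ in $L^2$, with supports in a compact subset of $\{\varrho>3\}$, and put $\psi_k=b_k*g$. The function $\bw_k\psi_k$ is a sum of two one-sided functions, obtained by splitting $\psi_k$ at $t_{0,k}$. As $D_k$ is now locally bounded, both are bounded multiples of competitors for $\Phi_{\sigma_k}(c_k)$. Thus
\begin{equation*}
  \langle U_k,b_k\rangle-\Lambda_k(\psi_k)=\langle v_k,P\bw_k\psi_k\rangle\to0.
\end{equation*}
We may assume that $b_k^\pm$ converge weakly. Then $\varphi_k\to\varphi$ in $\T$, and $b*g+\varphi=Pw$ for some $w$ compactly supported in $\{\varrho\geq1\}$. Applying \eqref{eq:norad} to $w_k^\pm$ and to the constant sequence $w$, we get
\begin{equation*}
  \Lambda_k(\psi_k)=-\Lambda_k(\varphi_k)+o(1)\to-\Lambda(\varphi)=\Lambda(b*g)=\langle U,b\rangle.
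\end{equation*}
So $\langle U_k,b_k\rangle\to\langle U,b\rangle$ for every such sequence, which is strong convergence.

Set $\mathcal M(R)=\int_{B_R}\zeta(\varrho)^2|U|^2\varrho^{-2}$. By \eqref{eq:norm} and \eqref{eq:temp}, for integers $R\geq1$,
\begin{equation}\label{eq:limit}
  1\leq\mathcal M(R)\leq C_JR^{4m_1},\qquad\int_{B_R}1_{\mathcal J}(\varrho)\frac{|U|^2}{\varrho^2}\leq L\mathcal M(R).
\end{equation}
Let $\chi_R$ be a standard cutoff at scale $R$, equal to $1$ on $B_R$ and supported in $B_{2R}$. Put $Y=\zeta(\varrho)\chi_RU$. We compute in the frame given by Lemma \ref{lem:rigid}.

We have $PU=0$ in $\{\varrho>1\}$. By \eqref{eq:temp} and this equation, $U$ is tame on $\{\varrho\geq4\}$. Multiply the equation by $(\zeta(\varrho)\chi_R)^2\overline U$, integrate and take real parts. With $\mu$ denoting also the operator $-i\partial_t-\Delta_{x''}$, we obtain
\begin{equation}\label{eq:IMS}
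  \|\nabla_{x'}Y\|^2+\langle\mu Y,Y\rangle=\iint|\nabla_x(\zeta(\varrho)\chi_R)|^2|U|^2
  \leq\Big(\frac{8L}{J^2}+o(1)\Big)\mathcal M(2R)
\end{equation}
as $R\to\infty$.

To bound the second term from below, truncate the $(t,x'')$-frequencies of $U$ smoothly at $R^{1/4}$, and those of $\chi_R$ at $R^{-7/8}$. Since $U$ is tame, this changes $Y$ and $\mu Y$ by $O(R^{-\infty})$ in $L^2$. The spectrum of $U$ lies in $\{\mu\geq0\}$, and $\zeta(\varrho)$ depends only on $x'$. So the truncated product has spectrum in $\{\mu\geq-CR^{-5/8}\}$. As $\varrho$ is bounded on the support of $Y$, it follows that $\langle\mu Y,Y\rangle\geq-o(1)\mathcal M(2R)$.

Each $\varrho_k(0,\cdot)$ satisfies \eqref{eq:H} with constant $C_0$, hence so does $\varrho$. Using test functions which spread out in $x''$, we may keep only $\nabla_{x'}$ in that inequality. Then \eqref{eq:IMS} gives
\begin{equation*}
  \mathcal M(R)\leq\|Y/\varrho\|^2\leq C_0^2\Big(\frac{8L}{J^2}+o(1)\Big)\mathcal M(2R).
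\end{equation*}
By \eqref{eq:limit}, there are arbitrarily large $R$ with $\mathcal M(2R)\leq2^{4m_1+1}\mathcal M(R)$. Hence $J^2\leq2^{4m_1+4}LC_0^2$. The numbers $m_1$ and $L$ depend only on $n$, so we may choose $J$ at the outset to violate this inequality. Proposition \ref{prop:weight} is proved. \qed

\subsection{An outgoing parametrix}
Let $\mathcal G$ be the class of bounded measurable functions with compact support in $\R\times E$.

\begin{proposition}\label{prop:par}
There is an operator $\Pi$, bounded on $L^r(E)$ for $1<r<\infty$, with $\Pi f+\overline{\Pi\overline f}=f$, and there are linear maps $\K$, $\mathcal E$ on $\mathcal G$ with the following properties. The function $\K G$ is bounded and continuous with values in $L^2$, is supported at positive distance from $\Omega$, and solves $P\K G=\Pi G+\mathcal EG$. For all admissible $(p,q)$,
\begin{align}
  \|d^{-1}\K G\|+\|d\,\mathcal EG\|&\lesssim\|G\|_{L^{p'}L^{q'}},\label{eq:K1}\\
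  \|\K G(t)\|_{L^\infty}&\lesssim\int_{-\infty}^t(t-s)^{-n/2}\|G(s)\|_{L^1}\,ds.\label{eq:K2}
\end{align}
The constants do not depend on $\Omega$.
\end{proposition}

\begin{proof}
Split $G$ into pieces $G_{\delta,s}$, supported where $8\delta\leq d<16\delta$ and $s\leq\delta^{-2}t<s+1$. Since $p',q'\leq2$,
\begin{equation*}
  \sum\|G_{\delta,s}\|^2_{L^{p'}L^{q'}}\leq\|G\|_{L^{p'}L^{q'}}^2.
\end{equation*}
By Lemma \ref{lem:sum}, it suffices to construct for each piece a block $(W,e)$ of size $C\|G_{\delta,s}\|_{L^{p'}L^{q'}}$, such that $PW-e=\Pi G_{\delta,s}$ and \eqref{eq:K2} holds. By scaling and translation we assume $(\delta,s)=(1,0)$. We abbreviate $\|G\|_{L^{p'}L^{q'}}$ to $\|G\|_*$.

\emph{Step 1: short times.} Cut the layer $\{8\leq d<16\}$ by a cubic grid into sets $Q_j$ of diameter at most $1$. Let $\ell_j$ be the affine function tangent to $d$ at a point of $Q_j$. Then $\ell_j\leq d$ everywhere and $7\leq\ell_j\leq17$ on $Q_j$.

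Take a real even Schwartz function with integral $1$ and Fourier transform supported in $[-1,1]$. Let $h$ be its primitive vanishing at $-\infty$, so that $h(\lambda)+h(-\lambda)=1$. Put $h_j=h(-i\nabla\ell_j\cdot\nabla)$, and define $\Pi=\sum_jh_j1_{Q_j}$ on this layer. The operators $h_j$ are uniformly bounded on $L^r$ and enlarge supports by at most $1$. The resulting supports have bounded overlap, also across scales. This gives the stated properties of $\Pi$.

Let $S_1(\tau)$ be the one-dimensional Schr\"odinger group. The kernel of $S_1(\tau)h(-i\partial)$ is
\begin{equation*}
  k(\tau,z)=\frac1{2\pi}\int e^{i(z\lambda-\tau\lambda^2)}h(\lambda)\,d\lambda.
\end{equation*}
By van der Corput's lemma, $|k|\lesssim\tau^{-1/2}$. For $0\leq\tau\leq1$ and $z\leq-2$, the kernel is smooth and decays rapidly in $z$, with all derivatives. Indeed, $h$ decays rapidly at $-\infty$, and for $\lambda\geq0$ the derivative of the phase has modulus $|z|+2\tau\lambda$. Each integration by parts there gains a factor $(|z|\jp\lambda)^{-1}$. In the same region $k$ vanishes to infinite order at $\tau=0$, since $k(0,\cdot)$ is supported in $[-1,1]$.

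Let $\kappa\in C_c^\infty(4,20)$ equal $1$ on $[7,17]$. It follows that
\begin{equation*}
  \beta(\tau)=S_1(-\tau)(1-\chi_+)S_1(\tau)h(-i\partial)\kappa
\end{equation*}
has a kernel in $\mathcal S(\R^2)$, which is smooth in $\tau\in[0,1]$ and vanishes to infinite order at $\tau=0$. Let $\beta_j(\tau)$ be this operator acting in the coordinate $\ell_j$, and put $B(\tau)=\theta(\tau)\sum_j(h_j-\beta_j(\tau))1_{Q_j}$ for $\tau\geq0$. Then
\begin{equation}\label{eq:B}
  S(\tau)B(\tau)=\theta(\tau)\sum_j\chi_+(\ell_j)S(\tau)h_j1_{Q_j},\qquad B(0)=\Pi.
\end{equation}

We record two properties of $B$. First, $\jp d^M\partial_\tau^iB(\tau)$ is bounded on $L^r$ for all $M$, $i$ and $1<r<\infty$. To see this, split the kernel of $\beta$ according to the distance $N$ from the diagonal. Each piece has norm $O(\jp N^{-\infty})$, and the images of the $Q_j$ overlap $O(\jp N^n)$ times. Second, for $\phi$ in a bounded subset of $\mathcal S$, and uniformly in $\xi,z\in\R^n$,
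\begin{equation}\label{eq:Bstar}
  \big|B'(\tau)^*[e^{i\xi\cdot}\phi(\cdot-z)](x)\big|\lesssim\tau^n\jp{x-z}^{-M}.
\end{equation}
This holds because all derivatives of $h$ are bounded, $\theta'$ vanishes near $0$, and $\beta$ vanishes to infinite order at $0$.

Now define, for $t\geq0$,
\begin{equation*}
  W_1(t)=-i\int_0^tS(t-s)B(t-s)G(s)\,ds,\quad\Psi(t)=\int_0^tS(t-s)B'(t-s)G(s)\,ds,
\end{equation*}
and extend both by zero. They are supported in $0\leq t\leq2$, and $PW_1=\Pi G+\Psi$. By \eqref{eq:B}, $W_1$ is supported in $\{d\geq1\}$ and satisfies \eqref{eq:K2}.

Let $\Theta(\tau)$ map $L^2$ into a Hilbert space and let $\tilde B(\tau)$ act on $L^{q'}$, both of class $C^1$ on $[0,2]$. Then, for $0\leq t\leq2$,
\begin{equation}\label{eq:dual}
  \Big\|\int_0^t\Theta(t-s)S(t-s)\tilde B(t-s)G(s)\,ds\Big\|\lesssim\|\Theta\|_{C^1}\|\tilde B\|_{C^1}\|G\|_*,
\end{equation}
in the norm of that space. Indeed, by the fundamental theorem of calculus we may suppose that $\Theta$ and $\tilde B$ are constant, at the price of restricting $s$ to subintervals. The estimate is then the dual Strichartz estimate in $\R^n$ \cite{KT}. In particular $\sup_t\|W_1(t)\|_2\lesssim\|G\|_*$.

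\emph{Step 2: decomposition of the error.} Choose $\gamma$ with $\widehat\gamma\in C_c^\infty((-1,1)^n)$ and $\sum_{\xi\in\Z^n}|\widehat\gamma(\cdot-\xi)|^2=1$. Let $c=(1,0,y,\xi)$ and $D_c(t)=d(y+2t\xi)$. At each time the functions $(T_c\gamma)(t)$ form a Parseval frame. Hence
\begin{equation*}
  \Psi=\sum_cT_c\psi_c,\qquad\psi_c=\alpha_c(t)\gamma(x),\qquad\alpha_c(t)=(\Psi(t),(T_c\gamma)(t)).
\end{equation*}
Up to a unimodular constant,
\begin{equation}\label{eq:back}
  S(s-t)(T_c\gamma)(t)=e^{i\xi\cdot x}\,(S(s-t)\gamma)(x-y-2s\xi).
\end{equation}
Put $A_c(t)=1+\min_{[0,t]}D_c$. We claim that
\begin{equation}\label{eq:coef}
  \sum_cA_c(t)^8|\alpha_c(t)|^2\lesssim\|G\|_*^2,\qquad0\leq t\leq2.
\end{equation}
Without the weight, this is \eqref{eq:dual}. Consider the indices with $A_c(t)\geq N$, where $N\geq16$, and split $B'=1_{d>N/2}B'+1_{d\leq N/2}B'$. The first part has $C^1$ norm $O(N^{-\infty})$. The range of the second part is supported at distance at least $N/4$ from $y+2s\xi$, for $0\leq s\leq t$. So in its contribution, by \eqref{eq:back}, we may replace $\gamma$ by
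\begin{equation*}
  \gamma^\tau=S(\tau)(1-\chi(8x/N))S(-\tau)\gamma,\qquad\tau=t-s.
\end{equation*}
This family is $O(N^{-\infty})$ in $C^1([0,2];\mathcal S)$. By \eqref{eq:bessel}, the map $\Theta(\tau)f=\big((f,(T_c\gamma^\tau)(t))\big)_c$ from $L^2$ to $\ell^2$ is $O(N^{-\infty})$ in $C^1$. Applying \eqref{eq:dual} to both parts and summing over dyadic $N$, we get \eqref{eq:coef}.

\emph{Step 3: long times.} Let $t_c$ minimize $D_c$ on $[0,2]$. Put $\psi_c^+=1_{t>t_c}\psi_c$ and $\psi_c^-=\psi_c-\psi_c^+$. Let $\bw_c,\be_c$ be given by Lemma \ref{lem:far} for $d_c$, with $t_0=t_c$ and $A=A_c(2)$. Set
\begin{equation*}
  W=W_1-\sum_cT_c\bw_c\psi_c^+,\qquad e=\sum_cT_c(\psi_c^-+\be_c\psi_c^+).
\end{equation*}
Then $PW=\Pi G+e$, and $W=0$ for $t<0$. By convexity, $A_c(t)=1+D_c(t)$ for $t\leq t_c$, and $A_c(t)=A_c(2)$ for $t\geq t_c$. So Lemma \ref{lem:orth}, \eqref{eq:far} and \eqref{eq:coef} show that $(W,e)$ is a block of size $C\|G\|_*$, with $\sigma=1/20$.

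It remains to prove \eqref{eq:K2} for the sum in $W$. By \eqref{eq:Bstar} and \eqref{eq:back},
\begin{equation*}
  \alpha_c^*(t):=\sup_{t'\leq t}|\alpha_c(t')|\lesssim\int_0^t\!\int\min(1,t-s)^n\jp{z-y-2s\xi}^{-2M}|G(s,z)|\,dz\,ds.
\end{equation*}
By property (a) and \eqref{eq:far}, $\bw_c\psi_c^+(t)=S(t)f$ with $|f|_m\leq C_m\alpha_c^*(t)$ for all $m$. Therefore
\begin{equation*}
  |T_c\bw_c\psi_c^+(t,x)|\lesssim\alpha_c^*(t)\jp t^{-n/2}\Big\langle\frac{x-y-2t\xi}{\jp t}\Big\rangle^{-M}.
\end{equation*}
Take $M=n+1$. After summing over $y$ we are left with
\begin{equation*}
  \sum_\xi\Big\langle\frac{x-z-2(t-s)\xi}{\jp t}\Big\rangle^{-M}\lesssim\min(1,t-s)^{-n},
\end{equation*}
where we used $0\leq s\leq1$. So the sum in $W$ is at most $C\jp t^{-n/2}\int_0^t\|G(s)\|_{L^1}\,ds$, and \eqref{eq:K2} follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:schr}}
We first prove that, for all admissible pairs,
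\begin{equation}\label{eq:Kstr}
  \|\K G\|_{L^pL^q}\lesssim\|G\|_{L^{p'}L^{q'}}.
\end{equation}
By \eqref{eq:green} and \eqref{eq:K1},
\begin{equation}\label{eq:energy}
  \|\K G\|_{L^\infty L^2}^2\lesssim\|G\|_{L^{p'}L^{q'}}\|\K G\|_{L^pL^q}+\|G\|_{L^{p'}L^{q'}}^2.
\end{equation}
This gives \eqref{eq:Kstr} for $p=\infty$.

Take a Whitney decomposition of $\{s<t\}$ into dyadic squares $I\times I'$. Let $\mathcal B_j(G,F)$ be the sum of $\langle\K(1_IG),1_{I'}F\rangle$ over the squares of side $2^j$. For $F,G\in\mathcal G$ we have $\langle\K G,F\rangle=\sum_j\mathcal B_j(G,F)$. Indeed, $\K$ is causal by \eqref{eq:K2}, and by the case $p=\infty$ the contribution of a neighbourhood of the diagonal tends to zero with its width. Interpolating on each square between that case and \eqref{eq:K2}, we get
\begin{equation*}
  |\langle\K G,F\rangle|\lesssim\iint|t-s|^{-2/p}\|G(s)\|_{L^{q'}}\|F(t)\|_{L^{q'}}\,ds\,dt.
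\end{equation*}
The Hardy--Littlewood--Sobolev inequality gives \eqref{eq:Kstr} for $p>2$.

Suppose that \eqref{eq:Kstr} holds for a pair $(p,q)$. Let $\mathcal RG(t)=\overline{G(-t)}$ and $w=\K G+\mathcal R\K\mathcal RG$. Then $Pw=G+e$, and by \eqref{eq:K1} and \eqref{eq:energy},
\begin{equation*}
  \|w\|_{L^\infty L^2}+\|w\|_{L^pL^q}+\|w/d\|+\|d\,e\|\lesssim\|G\|_{L^{p'}L^{q'}}.
\end{equation*}
Let $u\in C(\R;L^2(E))$ solve $Pu=F_1+F_2+F_3$ in $\R\times E$, with $F_2\in\mathcal G$. We integrate \eqref{eq:green} in time and take the supremum over $G$. This yields
\begin{equation}\label{eq:pair}
  \|u\|_{L^pL^q}\lesssim\|u\|_{L^\infty L^2}+\|u/d\|+\|d\,F_1\|+\|F_2\|_{L^{p'}L^{q'}}+\|F_3\|_{L^1L^2}.
\end{equation}

We turn to the endpoint. For $p>2$, the map $\K$ is bounded from $L^{p'}L^{q'}$ to $L^\infty L^2$, by \eqref{eq:energy}. It is also bounded from $L^1L^2$ to $L^pL^q$, by \eqref{eq:pair} with $u=\K G$. Together with \eqref{eq:K2} and H\"older's inequality in time, these bounds give
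\begin{equation}\label{eq:KT}
  |\mathcal B_j(G,F)|\lesssim2^{j\left(1-\frac n2+\frac n{2a}+\frac n{2b}\right)}\|G\|_{L^2L^{a'}}\|F\|_{L^2L^{b'}}
\end{equation}
in three cases: $a=b=\infty$; $2\leq a<2^*$ and $b=2$; $a=2$ and $2\leq b<2^*$. By interpolation, \eqref{eq:KT} holds for all $(a,b)$ near $(2^*,2^*)$. Keel and Tao \cite[Section 6]{KT} showed by real interpolation that any forms with this property satisfy
\begin{equation*}
  \sum_j|\mathcal B_j(G,F)|\lesssim\|G\|_{L^2L^{2_*}}\|F\|_{L^2L^{2_*}}.
\end{equation*}
So \eqref{eq:Kstr} and \eqref{eq:pair} hold for $p=2$ as well.

Now let $u$ solve \eqref{eq:schr}. By density we may assume $u_0\in C_c^\infty(E)$ and $F\in C_c^\infty(\R\times E)$. Then $u\in C(\R;H_0^1(E))$, so \eqref{eq:H} allows us to apply Proposition \ref{prop:weight} to $\theta(t/T)u$. Letting $T\to\infty$, and using the mass identity, we obtain
\begin{equation*}
  \|u/d\|\lesssim\|d\,F\|+\|u\|_{L^\infty L^2},\qquad\|u\|_{L^\infty L^2}^2\leq\|u_0\|_2^2+2\|d\,F\|\,\|u/d\|.
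\end{equation*}
Combining these with \eqref{eq:pair}, we get
\begin{equation}\label{eq:half}
  \|u\|_{L^\infty L^2}+\|u\|_{L^2L^{2^*}}+\|u/d\|\lesssim\|u_0\|_2+\|d\,F\|.
\end{equation}
This holds with any initial time and in both time directions. For $u_0=0$, duality therefore gives
\begin{equation*}
  \|u\|_{L^\infty L^2}+\|u/d\|\lesssim\|F\|_{L^2L^{2_*}},
\end{equation*}
and a second application of \eqref{eq:pair} gives $\|u\|_{L^2L^{2^*}}\lesssim\|F\|_{L^2L^{2_*}}$. Sources in $L^1L^2$ are handled by \eqref{eq:half} and Minkowski's inequality. The remaining exponents follow by interpolation. \qed

\subsection{Proof of Theorem \ref{thm:helm}}
We use an observation of Duyckaerts, recorded in \cite{BM}. By \eqref{eq:H} and Sobolev's inequality, the norms on the right of \eqref{eq:mainhelm} dominate the norm of $H^{-1}(E)$. The function $e^{-izt}u$ is thus the Duhamel solution of \eqref{eq:schr}, with datum $u$ and source $e^{-izt}(f_1+f_2)$. Restrict the source to $|t|\leq T$ and put $\gamma_T=\|e^{-izt}\|_{L^2(-T,T)}$. Theorem \ref{thm:schr} with $p=\tilde p=2$ gives
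\begin{equation*}
  \gamma_T\left(\|u\|_{L^{2^*}}+\|u/d\|_{L^2}\right)\leq C\|u\|_{L^2}+C\gamma_T\left(\|d\,f_1\|_{L^2}+\|f_2\|_{L^{2_*}}\right).
\end{equation*}
For every $z\in\C$ we have $\gamma_T\to\infty$ as $T\to\infty$, and \eqref{eq:mainhelm} follows. \qed

\end{document}
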